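\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\Q}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

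\begin{document}
\title{On the algebraic independence of Hecke eigenvalues in $p$-adic families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We prove that the Hecke eigenvalues at $p$ and at the unramified primes are algebraically independent functions on every Hida or Coleman family of cusp forms without complex multiplication. More precisely, the local components of such a family satisfy no polynomial relation, at one prime or between several, other than those imposed by the constancy of their Bernstein--Zelevinsky types.

We prove the analogous statement for normalized eigenvalues in Hida families of Hilbert modular forms when there is a prime of degree one above $p$. The main step is a bound, uniform in the level at $p$, for the number of newforms with given primitive character at $p$ that satisfy a given relation.
\end{abstract}

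\section*{Introduction}

This paper determines the polynomial relations among the Hecke eigenvalues of a $p$-adic family of cusp forms without complex multiplication. We first describe the families and the functions in question.

Let $p$ be an odd prime and $N$ an integer prime to $p$. Let $\mc{C}$ be a geometrically irreducible component, with its reduced structure, of the cuspidal eigencurve of tame level $\Gamma_1(N)$. Each point $x$ of $\mc{C}$ carries a two dimensional Galois representation $\rho_x$, and we call $x$ \textit{classical} if it comes from a cusp form of weight at least $2$. For each prime $\ell\ne p$, fix a lift $\Phi_\ell$ of the arithmetic Frobenius. We then have the following analytic functions on $\mc{C}$:
\begin{itemize}
\item $a_p$, the eigenvalue of $U_p$;
\item $a_\ell=\tr\rho_x(\Phi_\ell)$, which is the $\ell$th Fourier coefficient if $\ell\nmid Np$;
\item $d_\ell=\det\rho_x(\Phi_\ell)$, which for $\ell\nmid Np$ equals $\chi(\ell)\ell^{k-1}$ at a form of weight $k$ and character $\chi$.
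\end{itemize}
We call $\ell\ne p$ \textit{principal} if every classical point of $\mc{C}$ is in the principal series at $\ell$. All primes not dividing $Np$ are principal. We say $\mc{C}$ has \textit{complex multiplication} (CM) if there is an imaginary quadratic field such that $a_\ell=0$ for all $\ell\nmid Np$ inert in it.

Mundy \cite{Mun} has shown that in a generically irreducible family of representations of $p$-adic $GL_n$, the Bernstein--Zelevinsky segments are locally constant up to unramified twists. Under an unlinkedness hypothesis, he also shows that epsilon factors vary coherently. These results identify the parameters that are allowed to move in a family. They leave open whether the parameters really do move when the family is of global origin, and whether those at different primes are tied to one another. Our main result answers both questions for the eigencurve. It is proved as Theorem \ref{thmeigencurve} below.

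\begin{introthm}
\label{ithmmain}
Assume $\mc{C}$ does not have CM. Then the functions
\[a_p,\qquad a_\ell\quad(\ell\textrm{ principal}),\qquad d_\ell\quad(\ell\ne p)\]
are algebraically independent over $\Qbar_p$.
\end{introthm}

The list cannot be enlarged by any further $a_\ell$, because $a_\ell^2/d_\ell$ is constant when $\ell$ is not principal. In Mundy's language, the theorem says that the unramified twists at any finite set of primes fill out a Zariski dense subset of the torus in which they live; see Section \ref{secremarks}.

Here are two concrete consequences (Corollary \ref{corconcrete}). In a Hida family without CM, any nontrivial identity among the functions above, such as $a_\ell^2=4d_\ell$ or $a_\ell=a_{\ell'}$, holds for only finitely many members. And on any $\mc{C}$ without CM, all but countably many points are eigenforms whose Fourier coefficients at the primes not dividing $N$ are algebraically independent over $\Q$.

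Most of our work is done over a totally real field $F$. If $\pi$ is a cuspidal representation of $GL_2(\A_F)$ with Satake parameters $\alpha,\beta$ at $v$, put $A_v(\pi)=(\alpha+\beta)^2/\alpha\beta$. The following is Theorem \ref{thmhilbert}.

\begin{introthm}
\label{ithmhilbert}
Assume $F$ has a prime $\mf{p}$ with $F_{\mf{p}}=\Q_p$. On a nearly ordinary Hida family of Hilbert cusp forms of tame level $\mf{n}$ which has a classical member without CM, the functions $A_v$, $v\nmid\mf{n}p$, are algebraically independent.
\end{introthm}

The difficulty in both theorems is that a single family may contain very few of the forms of any given weight and level, so equidistribution says nothing about it directly. Our starting point is that a polynomial relation passes to all Galois conjugates of the classical members, and that the forms satisfying a relation are extremely scarce. The next statement is a special case of Theorem \ref{thmcount}.

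\begin{introthm}
\label{ithmcount}
Fix $k\geq 2$, distinct primes $\ell_1,\dotsc,\ell_m\nmid Np$, and a nonzero polynomial $P$ in $m$ variables. There is a constant $C$ with the following property. For every $n\geq1$ and every character $\chi$ modulo $Np^n$ whose $p$-part has conductor $p^n$, at most $C$ newforms of weight $k$, level $Np^n$ and character $\chi$ satisfy $P(A_{\ell_1},\dotsc,A_{\ell_m})=0$.
\end{introthm}

The ambient spaces of cusp forms have dimension of order $p^n$. To prove the theorem we pass to a congruence tower with group $SL_2(\Z_p)$. The trace formula shows that the forms in question contribute $o(p^{3n})$ to the homology at level $p^n$, and a theorem of Harris on Iwasawa modules improves this to $O(p^{2n})$. Each form contributes at least $p^n$ and has about $p^n$ conjugates with different characters. These two factors use up the whole estimate.

A relation on a family therefore forces its members of any fixed weight to have Hecke fields of bounded degree over cyclotomic fields. We deduce that the traces of the $A_v$ down to weight space are algebraic over the ring spanned by the functions $w^s$, $s\in\Z_p$, where $w$ is the value of the weight at a fixed $u\in1+p\Z_p$. Comparing different weights shows that, for the exponents $s$ that occur, fixed powers of the $u^s$ are Weil numbers in a single number field. This makes the traces constant at a positive proportion of primes, which is only possible in the presence of CM. Finally, complex conjugation separates $a_p$ and the $d_\ell$ from the totally real numbers $A_\ell$.

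We now comment on earlier work. The closest is that of Hida. He characterized the ordinary families with CM by the growth of their Hecke fields over $\Q(\mu_{p^\infty})$ \cite{Hid11,Hid14a}, and he proved the transcendence of individual Hecke operators on ordinary families without CM \cite{Hid14b}. His transcendence is over the ring of all diamond operators, so it is not contained in Theorem \ref{ithmmain}. Our theorem treats all the primes simultaneously, excepts none of them, and allows positive slope. For the single equation $a_\ell=0$, Calegari and Talebizadeh Sardari \cite{CS} proved, for odd $\ell$, a finiteness theorem for all forms without CM of fixed level and even weight. Their method uses the special shape of the $\ell$-adic representation when $a_\ell=0$.

Several of our tools also have a history. Iwasawa modules were used to save powers in counts of automorphic forms by Calegari and Emerton \cite{CE}, and we believe that their relevance to a prescribed Hecke eigenvalue was first pointed out, informally, by Calegari. Our Theorem \ref{thmfields} is a variant of Hida's characterization, with a different proof that works over an annulus. Loxton's theorem on cyclotomic integers \cite{Lox} was brought into the study of Hida families by Stubley \cite{Stu}, and Lemma \ref{lemrigid} is a relative of rigidity results in \cite{Mon,Hid11,Stu}. For components of positive slope we use the halo conjecture, proved by Diao and Yao \cite{DY} following Liu, Wan and Xiao \cite{LWX}.

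The paper has seven sections. Section \ref{secbackground} collects known results, and Section \ref{seccount} proves Theorem \ref{ithmcount}. Section \ref{secexp} contains the $p$-adic analysis, which Section \ref{secfamilies} applies to an abstract notion of family. Theorems \ref{ithmmain} and \ref{ithmhilbert} are deduced in Sections \ref{seceigencurve} and \ref{sechilbert}. Section \ref{secremarks} returns to segments and epsilon factors.

\subsection*{Notation and conventions}
Throughout, $p$ is odd and $\ord$ is the $p$-adic valuation with $\ord(p)=1$. We fix an isomorphism $\Qbar_p\cong\C$. The letter $\zeta$ always denotes a $p$-power root of unity, and ``almost all $\zeta$'' means all but finitely many. We write $\Q_\infty=\Q(\mu_{p^\infty})$.

We fix a totally real field $F$, with Galois closure $F'$, and a prime $\mf{p}$ with $F_{\mf{p}}=\Q_p$. Let $\tau_0:F\to\Q_p\subset\C$ be the resulting embedding. At a finite place $v$ we fix a uniformizer $\varpi_v$ and write $q_v$ for the order of the residue field. We also fix $u\ne1$ in $1+p\Z_p$, and we put $n_0=\ord(u-1)$ and $Z=u^{\Z_p}=1+p^{n_0}\Z_p$.

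\section{Background on Hilbert modular forms and Iwasawa modules}
\label{secbackground}

A \textit{weight} is a representation $V=\bigotimes_\tau\mathrm{Sym}^{k_\tau-2}\otimes\det^{m_\tau}$ of $\mathrm{Res}_{F/\Q}GL_2$ with all $k_\tau\geq2$ and with $k_\tau+2m_\tau$ independent of $\tau$. A cuspidal representation $\pi$ of $GL_2(\A_F)$ \textit{has weight} $V$ if $\pi_\infty$ is the discrete series with the infinitesimal and central characters of $V^\vee$. It \textit{has CM} if it is isomorphic to its twist by a nontrivial character, which is then the quadratic character of a CM extension of $F$.

If $\pi_v$ is an irreducible principal series $\mu_1\boxplus\mu_2$, possibly ramified, we set
\begin{equation}
\label{eqA}
A_v(\pi)=z+z^{-1}+2,\qquad z=\mu_1\mu_2^{-1}(\varpi_v).
\end{equation}
This number does not change when $\pi$ is twisted. We use the following facts about a representation $\pi$ of weight $V$.
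\begin{enumerate}[label=(H\arabic*)]
\item Every $\pi_v$ is essentially tempered (Deligne; Blasius \cite{Bla}). Hence $A_v(\pi)\in[0,4]$.
\item For $\sigma\in\Aut(\C)$ there is a cuspidal ${}^\sigma\pi$ with finite part $\pi_f\otimes_\sigma\C$. Its weight is a conjugate of $V$, and equals $V$ if $\sigma$ fixes $F'$. The number $A_v(\pi)$ is algebraic and $A_v({}^\sigma\pi)=\sigma A_v(\pi)$. If $\pi_v$ is unramified, then $q_v^bA_v(\pi)$ is an algebraic integer for some $b$ depending only on $V$. See \cite{Shi}.
\item The adjoint of the Galois representation of $\pi$ is a continuous three dimensional $\Qbar_p$-representation $\theta_\pi$ of $G_F$ with trivial determinant. It satisfies $\tr\theta_\pi(\mathrm{Frob}_v)=A_v(\pi)-1$ at unramified $v\nmid p$, and its Hodge--Tate weights at $\mf{p}$ are $0$ and $\pm(k_{\tau_0}-1)$. If $\pi$ does not have CM, then $\theta_\pi$ is irreducible on every open subgroup. See \cite{Car,Tay,Ski,Rib}.
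\end{enumerate}
By (H1) and (H2), $A_v(\pi)$ is totally real with all conjugates in $[0,4]$.

\begin{definition}
Let $\mf{n}$ be an ideal prime to $\mf{p}$. We write $\Pi(V,\mf{n},\zeta)$ for the set of cuspidal $\pi$ of weight $V$ whose conductor away from $\mf{p}$ divides $\mf{n}$, and for which $\pi_{\mf{p}}$ is a principal series $\mu_1\boxplus\mu_2$ with
\[\mu_1\mu_2(u)=1,\qquad \mu_1\mu_2^{-1}(u)=\zeta^{\pm1}.\]
\end{definition}

Now let $G_n$ be the kernel of $SL_2(\Z_p)\to SL_2(\Z/p^n)$, for $n\geq 1$. Let $\O$ be the ring of integers in a finite extension of $\Q_p$.

\begin{theorem}[Harris]
\label{thmharris}
Let $M$ be a finitely generated $\O[[G_1]]$-module. There is a constant $C_M$ such that the coinvariants of $M$ satisfy
\[\rank_{\O}M_{G_n}=C_Mp^{3n}+O(p^{2n}).\]
\end{theorem}

\begin{proof}
This is \cite[Theorem 1.10]{Har} for a group of dimension three. A complete proof is also given in \cite[Theorem 2.1]{BLLS}.
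\end{proof}

\section{A theorem on the number of forms satisfying a relation}
\label{seccount}

In this section we fix $V$, $\mf{n}$, a finite set $S$ of finite places not above $p$, and a nonzero polynomial $P$ in variables indexed by $S$. We say that $\pi$ \textit{satisfies} $P$ if $\pi_v$ is a principal series for all $v\in S$ and $P((A_v(\pi))_{v\in S})=0$.

There is a nonzero polynomial with rational coefficients which vanishes at every algebraic zero of $P$. To see this, expand the coefficients of $P$ in a basis of $\C$ over $\Qbar$, choose a nonzero component, and take the product of its conjugates. So we may assume that $P$ has rational coefficients.

\begin{theorem}
\label{thmcount}
The number of $\pi\in\Pi(V,\mf{n},\zeta)$ which satisfy $P$ is bounded independently of $\zeta$.
\end{theorem}

This implies Theorem \ref{ithmcount}. Indeed, the newforms there are in the principal series at $p$. Twisting them by one character of $p$-power conductor, which depends only on $\chi$, puts them all in a single set $\Pi(V,N,\zeta)$.

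We set up the tower used in the proof. Let $r\in\{0,1\}$ have the parity of $[F:\Q]$. Let $D$ be a quaternion algebra over $F$ which is split at all finite places and at exactly $r$ real places. Choose a compact open subgroup $K_SK^{S,\mf{p}}$ of $GL_2(\A_{F,f}^{\mf{p}})$ inside the principal congruence subgroup of level $\mf{n}$. Regarding $Z$ as a group of scalar matrices at $\mf{p}$, put
\[K_n=K_SK^{S,\mf{p}}\cdot ZG_n,\qquad \Sh_n=D^\times\backslash(\C\smallsetminus\R)^r\times GL_2(\A_{F,f})/K_n.\]
We take $K^{S,\mf{p}}$ small enough that all stabilizers in $D^\times$ are central. By Chevalley's theorem on congruence subgroups of units, we can also arrange that every unit of $\O_F$ lying in $K^{S,\mf{p}}$ is totally positive and lies in $K_S$.

Neither $F^\times\cap K_n$ nor $\det(K_n)$ depends on $n$. It follows that $\Sh_n\to\Sh_1$ is a Galois covering with group $G_1/G_n$, and that for $r=1$ the number of connected components of $\Sh_n$ is constant. If $F=\Q$, then $\Sh_n$ has $O(p^{2n})$ cusps. Otherwise it is compact.

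For $\O$ large enough, the weight $V$ gives a local system $\mc{V}$ of free $\O$-modules on these spaces. By the theorems of Eichler--Shimura and Jacquet--Langlands, the space $H_n=H_r(\Sh_n,\mc{V})\otimes\C$ has the Hecke stable summand
\[H_n^{\mathrm{cusp}}=\bigoplus_{\pi\textrm{ of weight }V}(\pi_f^{K_n})^{\oplus2^r}.\]
Its complement comes from cusps and from one dimensional representations, and has dimension $O(p^{2n})$. Let $b_n$ be the dimension of the part of $H_n^{\mathrm{cusp}}$ coming from those $\pi$ which satisfy $P$.

We cut out this part using the Bernstein center of $\prod_{v\in S}GL_2(F_v)$ \cite{Ber}. Let $e$ be the idempotent which acts by $1$ on the subquotients of representations induced from the Borel subgroup, and by $0$ on all other irreducible representations. Let $\alpha_v=e\alpha_v$ be the element which acts on these subquotients by the formula \eqref{eqA}. If the component at $v$ is a twist of the Steinberg representation, then $\alpha_v$ acts by $(q_v+1)^2/q_v$, which is larger than $4$. Elements of the center act on $K_S$-fixed vectors through compactly supported functions, and so they give Hecke operators on $H_n$.

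\begin{lemma}
\label{lemlittleo}
We have $b_n=o(p^{3n})$.
\end{lemma}

\begin{proof}
We use the standard limit multiplicity argument; compare \cite{Ser,Shin}. Let $\nu_n$ be $p^{-3n}$ times the counting measure on $\R^S$ of the joint eigenvalues of the $\alpha_v$ on $eH_n^{\mathrm{cusp}}$. By (H1), these measures are supported in a fixed compact set. For a polynomial $Q$, let $f$ be the $K_S$-biinvariant function through which $eQ(\alpha)$ acts, so that
\[\nu_n(Q)=p^{-3n}\tr(f|H_n^{\mathrm{cusp}}).\]
Since $eQ(\alpha)$ is invariant under unramified twists, $f$ is supported on elements whose determinant is a unit.

We compute this trace by the Eichler--Selberg formula. Up to the action of $F^\times\cap K_1$, only finitely many noncentral classes $\gamma$ which are elliptic at the real places contribute at level $K_1$. Such a class can contribute at level $K_n$ only if $\tr(\gamma)^2/\det(\gamma)\equiv4\pmod{\mf{p}^n}$, so none does for large $n$. One dimensional representations contribute $O(1)$. For $F=\Q$ there are also hyperbolic and parabolic terms. These contribute a bounded amount for each cusp, and so $O(p^{2n})$ in total. A central element which contributes is a unit, and it lies in $K_1$ by our choice of $K^{S,\mf{p}}$. Thus, for a constant $C$ independent of $Q$,
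\[\lim_{n\to\infty}\nu_n(Q)=Cf(1)=C\int e(\pi_S)\,Q(\alpha(\pi_S))\dim(\pi_S^{K_S})\,d\mu^{\mathrm{pl}}(\pi_S),\]
where $\mu^{\mathrm{pl}}$ is the Plancherel measure. By the Weierstrass approximation theorem, $\nu_n$ converges weakly to the measure $\nu$ defined by the right hand side.

The part of $\nu$ on $[0,4]^S$ comes from finitely many compact tori of unitary principal series. On each of these, $\mu^{\mathrm{pl}}$ is absolutely continuous with respect to Haar measure, and $P(\alpha)$ is a nonzero Laurent polynomial. Hence the closed set $\{P=0\}\cap[0,4]^S$ has $\nu$-measure zero. Its $\nu_n$-measure is $p^{-3n}b_n$, which therefore tends to zero.
\end{proof}

\begin{proposition}
\label{propbigO}
We have $b_n=O(p^{2n})$.
\end{proposition}

\begin{proof}
Put
\[h=eP(\alpha),\qquad h'=e\prod_{v\in S}\left(\alpha_v-\frac{(q_v+1)^2}{q_v}\right).\]
By (H1), a representation $\pi$ satisfies $P$ exactly when $h$ acts on it by zero and $h'$ does not. Therefore
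\begin{equation}
\label{eqdifference}
b_n=\dim(H_n/hH_n)-\dim(H_n/(hH_n+h'H_n))+O(p^{2n}).
\end{equation}
After enlarging $\O$ and scaling $h$ and $h'$, we may assume that both act on homology with coefficients in $\mc{V}$. They do so compatibly in $n$, and they commute with $G_1$.

Replace $\Sh_1$ by a homotopy equivalent finite cell complex. The inverse limit of the chain complexes of the $\Sh_n$ is then a bounded complex of finite free $\O[[G_1]]$-modules. Its homology groups
\[M_i=\varprojlim_nH_i(\Sh_n,\mc{V})\]
are finitely generated, because $\O[[G_1]]$ is noetherian.

We claim that the Hecke equivariant map $(M_r)_{G_n}\to H_r(\Sh_n,\mc{V})$ has kernel and cokernel of bounded rank. For $r=0$ it is an isomorphism. For $r=1$ the Hochschild--Serre spectral sequence gives an exact sequence
\[H_2(G_n,M_0)\to(M_1)_{G_n}\to H_1(\Sh_n,\mc{V})\to H_1(G_n,M_0)\to0.\]
Here $M_0$ is finitely generated over $\O$, say by $m$ elements, because the number of components of $\Sh_n$ is constant. The group $G_n$ is uniform of dimension three, so its trivial module has a free resolution with ranks $1,3,3,1$ \cite{Laz}. The two outer terms thus have rank at most $3m$, which proves the claim.

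It follows that, up to $O(1)$, the two dimensions in \eqref{eqdifference} are the ranks of the $G_n$-coinvariants of $M_r/hM_r$ and of $M_r/(hM_r+h'M_r)$. Theorem \ref{thmharris} now gives $b_n=C'p^{3n}+O(p^{2n})$ for some constant $C'$, and Lemma \ref{lemlittleo} gives $C'=0$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thmcount})]
Write $\Pi_P(\zeta)$ for the set in question. Suppose $\zeta$ has order $p^m$ with $m\geq1$, and put $n=m+n_0$. For $\pi\in\Pi_P(\zeta)$, the group $Z$ acts trivially on $\pi_{\mf{p}}=\mu_1\boxplus\mu_2$, and $\mu_1\mu_2^{-1}$ is trivial on $1+p^n\Z_p$. So by the Iwasawa decomposition,
\[\dim\pi_f^{K_n}\geq\dim\pi_{\mf{p}}^{ZG_n}=\vert\mathbb{P}^1(\Z/p^n)\vert\geq p^n.\]
By Proposition \ref{propbigO}, the union of the $\Pi_P(\zeta')$ over all $\zeta'$ of order $p^m$ therefore has $O(p^m)$ elements. Each element belongs to at most two of these sets.

Since $P$ is rational, (H2) shows that every $\sigma\in\Aut(\C/F')$ maps $\Pi_P(\zeta)$ bijectively to $\Pi_P(\sigma\zeta)$. The orbit of $\zeta$ has at least $p^{m-1}(p-1)/[F':\Q]$ elements. Hence $\vert\Pi_P(\zeta)\vert=O(1)$.
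\end{proof}

\section{Detecting exponentials at roots of unity}
\label{secexp}

Let $\mc{B}$ be the ring of germs of bounded analytic functions at the boundary of the disc $\vert w-1\vert<1$. Thus an element of $\mc{B}$ is a Laurent series $g=\sum g_i(w-1)^i$, with bounded coefficients in a finite extension of $\Q_p$, which converges on some annulus $r_0<\vert w-1\vert<1$. For $g\ne0$, let $\mu(g)$ be the minimum of the $\ord(g_i)$, and let $\lambda(g)$ be the least index at which it is attained. Then
\begin{equation}
\label{eqmulambda}
\ord g(w)=\mu(g)+\lambda(g)\ord(w-1)
\end{equation}
once $\vert w-1\vert$ is close enough to $1$. In particular $\mc{B}$ is a domain, and an element of $\mc{B}$ which vanishes at infinitely many $\zeta$ is zero.

Let $\mc{E}\subset\mc{B}$ be the $\Qbar_p$-span of the functions $w^s$, $s\in\Z_p$. These functions are linearly independent modulo $p$, as one sees by reducing further modulo $w^{p^n}-1$ for large $n$. Hence
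\begin{equation}
\label{eqgauss}
\mu\Big(\sum_sc_sw^s\Big)=\min_s\ord(c_s),
\end{equation}
and $\mc{E}$ is the group algebra of the abstract group $\Z_p$. It is a filtered union of Laurent polynomial rings, so it is integrally closed.

The first lemma is an easy case of results of Cassels \cite{Cas} and Loxton \cite{Lox}.

\begin{lemma}
\label{lemloxton}
For every $B$ there are an integer $J$ and a finite set $\Omega\subset\Z[\mu_p]$ with the following property. If $\zeta\ne1$, and if all conjugates of $y\in\Z[\zeta]$ have absolute value at most $B$, then $y=\sum_{j=1}^J\omega_j\zeta^{s_j}$ with $\omega_j\in\Omega$ and $s_j\in\Z$.
\end{lemma}

\begin{proof}
Let $p^n$ be the order of $\zeta$, and write $y=\sum_{0\leq i<p^{n-1}}\omega_i\zeta^i$ with $\omega_i\in\Z[\mu_p]$. Fix an embedding $\sigma$ of $\Q(\mu_p)$ in $\C$. Averaging $\vert y\vert^2$ over its extensions to $\Q(\zeta)$ gives $\sum_i\vert\sigma\omega_i\vert^2\leq B^2$. So the $\omega_i$ lie in a finite set. For $\omega_i\ne0$, the average of $\vert\sigma\omega_i\vert^2$ over $\sigma$ is at least $1$. Hence at most $B^2$ of the $\omega_i$ are nonzero.
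\end{proof}

\begin{lemma}
\label{lemrigid}
Let $G(w;X_1,\dotsc,X_m)\in\mc{B}[X_1,\dotsc,X_m]$. Assume that for infinitely many $\zeta$ there are integers $s_j(\zeta)$ with
\[G(\zeta;\zeta^{s_1(\zeta)},\dotsc,\zeta^{s_m(\zeta)})=0.\]
Then for infinitely many of these $\zeta$, there are $s_j\in\Z_p$ and $\eta_j\in\mu_{p^\infty}$ such that $\eta_j\zeta^{s_j}=\zeta^{s_j(\zeta)}$ and
\[G(w;\eta_1w^{s_1},\dotsc,\eta_mw^{s_m})=0\quad\textrm{in }\mc{B}.\]
\end{lemma}

\begin{proof}
Pass to a sequence of $\zeta$ along which each $s_j(\zeta)$ converges in $\Z_p$, say to $s_j$, and put $\eta_j=\zeta^{s_j(\zeta)-s_j}$. Let $p^n$ be the order of $\zeta$ and $p^{n'}$ the largest order of an $\eta_j$. Then $n-n'\to\infty$.

Let $E$ be a finite extension of $\Q_p$ over which $G$ is defined, with residue field $\mathbb{F}$. The coefficients of $G(w;w^{s_1}X_1,\dotsc,w^{s_m}X_m)$ span a finite dimensional $E$-subspace of $\mc{B}$. Its elements with $\mu\geq0$ form a lattice whose reduction embeds in $\mathbb{F}((w-1))$. By lifting an echelon basis of this reduction, we can write
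\[G(w;w^{s_1}X_1,\dotsc,w^{s_m}X_m)=\sum_ig_i(w)H_i(X),\qquad H_i\in E[X],\]
where all $\mu(g_i)=0$ and the $\lambda(g_i)$ are distinct.

By hypothesis $\sum_ig_i(\zeta)H_i(\eta)=0$. By \eqref{eqmulambda}, for large $n$ the numbers $\ord g_i(\zeta)$ are distinct and of size $O(p^{-n})$. On the other hand, the $H_i(\eta)$ lie in $E(\mu_{p^{n'}})$, where two distinct valuations differ by at least $p^{-n'}/[E:\Q_p]$. So once $n-n'$ is large, the nonzero terms of the sum have distinct valuations. This forces $H_i(\eta)=0$ for all $i$, and the lemma follows.
\end{proof}

\begin{proposition}
\label{propexp}
Let $t\in\mc{B}$ and let $B$ be a positive integer. Assume that for almost all $\zeta$, the number $Bt(\zeta)$ is an algebraic integer of degree at most $B$ over $\Q(\zeta)$, and all conjugates of $t(\zeta)$ have absolute value at most $B$. Then $t$ is integral over $\mc{E}$, and its monic minimal polynomial
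\[\Psi(w,Y)=\sum_{j,s}c_{j,s}w^sY^j\in\mc{E}[Y]\]
has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The $c_{j,s}$ are algebraic numbers.
\item For infinitely many $\zeta$, every root of $\Psi(\zeta,Y)$ is a Galois conjugate of $t(\zeta)$.
\item For almost all $\zeta$, all the $c_{j,s}$ lie in $\Q_\infty(t(\zeta))$.
\end{enumerate}
\end{proposition}

\begin{proof}
After scaling $t$, we may assume the $t(\zeta)$ are algebraic integers. Apply Lemma \ref{lemloxton} to the coefficients of the minimal polynomial of $t(\zeta)$ over $\Q(\zeta)$. By the pigeonhole principle, there is one polynomial $\Theta\in\Z[\mu_p][X_1,\dotsc,X_m,Y]$, monic in $Y$, such that for infinitely many $\zeta$ this minimal polynomial has the form $\Theta(\zeta^{s_1(\zeta)},\dotsc,\zeta^{s_m(\zeta)},Y)$.

Now apply Lemma \ref{lemrigid} to $G=\Theta(X,t)$. For infinitely many $\zeta$ we obtain a monic polynomial
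\[\Theta_\zeta(w,Y)=\Theta(\eta_1w^{s_1},\dotsc,\eta_mw^{s_m},Y)\in\mc{E}[Y]\]
which has $t$ as a root, and which specializes at $w=\zeta$ to the minimal polynomial of $t(\zeta)$. So $t$ is integral over $\mc{E}$. As $\mc{E}$ is integrally closed, $\Psi$ lies in $\mc{E}[Y]$ and divides $\Theta_\zeta$ there. This proves (b).

The group $\Aut(\Qbar_p/\Qbar)$ acts on $\mc{E}[Y]$ through the coefficients of the monomials $w^sY^j$. It fixes $\Theta_\zeta$, so it permutes its finitely many monic divisors. Each $c_{j,s}$ therefore has a finite orbit, which proves (a).

Finally, $\Psi$ has finitely many conjugates $\Psi^\sigma$ under $\Gal(\Qbar/\Q_\infty)$. If $\Psi^\sigma\ne\Psi$, then $\Psi^\sigma(w,t)$ is a nonzero element of $\mc{B}$, so it is nonzero at almost all $\zeta$. But if $\sigma$ fixes $t(\zeta)$, then $\Psi^\sigma(\zeta,t(\zeta))=\sigma(\Psi(\zeta,t(\zeta)))=0$. So for almost all $\zeta$, every $\sigma$ which fixes $t(\zeta)$ also fixes $\Psi$. This proves (c).
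\end{proof}

We also need to pass from the values of an element of $\mc{E}$ to its coefficients.

\begin{lemma}
\label{lemcoeffs}
Let $\ell\ne p$ be a prime, and let $b=\sum_sb_sw^s\in\mc{E}$ have algebraic coefficients. Assume that for infinitely many $\zeta$, the number $b(\zeta)$ is totally real and integral over $\Z[1/\ell]$. Then each $b_s$ is integral over $\Z[1/\ell]$, and $\iota(b_s)=b_{-s}$ for every complex conjugation $\iota\in G_\Q$.
\end{lemma}

\begin{proof}
The function $\sum_s(\iota(b_s)-b_{-s})w^{-s}$ vanishes at the given $\zeta$, so it is zero.

Let $L$ be a number field containing $\mu_p$ and the $b_s$. A $p$-power root of unity outside $L$ has trace zero to $L$. So for $\zeta$ of large order,
\[[L(\zeta):L]\,b_s=\tr_{L(\zeta)/L}(\zeta^{-s}b(\zeta)).\]
The degree is a power of $p$, so $b_s$ is integral over $\Z[1/p\ell]$.

It remains to treat the primes above $p$. Let $\sigma\in G_\Q$ and put $b^\sigma=\sum_s\sigma(b_s)w^s$. Then $\ord b^\sigma(\sigma\zeta)\geq0$ for the given $\zeta$. Letting the order of $\zeta$ grow in \eqref{eqmulambda}, we get $\mu(b^\sigma)\geq0$. By \eqref{eqgauss}, this says that $\ord\sigma(b_s)\geq0$ for all $s$.
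\end{proof}

\section{Application to families over the boundary of weight space}
\label{secfamilies}

We now isolate the properties of a family that our argument uses. Let $\Sigma$ be a set of finite places of $F$ not above $p$ which contains all but finitely many places.

\begin{definition}
\label{deffamily}
A \textit{boundary family} is a triple $(X,w,(A_v)_{v\in\Sigma})$, where:
\begin{itemize}
\item $X$ is a nonempty reduced rigid space over a finite extension of $\Q_p$,
\item $w$ is a finite flat map from $X$ to an annulus $r_0<\vert w-1\vert<1$,
\item each $A_v$ is a bounded analytic function on $X$.
\end{itemize}
We require that there be an ideal $\mf{n}$, an infinite set $\mc{K}$ of integers $k\geq2$, and weights $V_k$ with $k_{\tau_0}=k$, such that the following holds. For each $k\in\mc{K}$, for almost all $\zeta$, and for every $\Qbar_p$-point $x$ of $X$ over $u^k\zeta$, there is a $\pi_x\in\Pi(V_k,\mf{n},\zeta)$ which is a principal series at each $v\in\Sigma$ and has $A_v(\pi_x)=A_v(x)$. We call these pairs $(k,\zeta)$, and these points $x$, \textit{arithmetic}.
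\end{definition}

\begin{theorem}
\label{thmfields}
Let $(X,w,(A_v))$ be a boundary family. Assume that for each $k\in\mc{K}$, the degree of $\Q(\zeta)(A_v(x):v\in\Sigma)$ over $\Q(\zeta)$ is bounded as $\zeta$ varies and $x$ runs over the arithmetic points above $u^k\zeta$. Then $\pi_x$ has CM for every arithmetic $x$.
\end{theorem}

\begin{proof}
Let $d$ be the degree of $w$. For $v\in\Sigma$ prime to $\mf{n}$, let $t_v\in\mc{B}$ be the trace of $A_v$ along $w$. Its value at a point is the sum of the values of $A_v$ at the $d$ points of the fiber, counted with multiplicity. In Steps 1 to 3 we show that many of the $t_v$ are constant, and in Step 4 we deduce the theorem.

\textit{Step 1.} Fix $k\in\mc{K}$. By hypothesis there is a $B_k$ such that, for arithmetic $(k,\zeta)$, the numbers $t_v(u^k\zeta)$ for all $v$ together generate an extension of $\Q(\zeta)$ of degree at most $B_k$. By (H1) and (H2), they are totally real with conjugates in $[0,4d]$, and their denominators divide a power of $q_v$ independent of $\zeta$. So Proposition \ref{propexp} applies to $t_v(u^kw)$.

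The substitution $w\mapsto u^kw$ is an automorphism of $\mc{B}$ which preserves $\mc{E}$. Hence $t_v$ itself is integral over $\mc{E}$. If its minimal polynomial is
\[\Psi_v(w,Y)=\sum_{j,s}c_{v,j,s}w^sY^j,\]
then that of $t_v(u^kw)$ has coefficients $c_{v,j,s}u^{ks}$. By Proposition \ref{propexp} (c), any finite set of these coefficients lies in the extension of $\Q_\infty$ generated by the $t_v(u^k\zeta)$ for one suitable $\zeta$. Therefore the field
\[L_k=\Q_\infty(c_{v,j,s}u^{ks}:\textrm{all }v,j,s)\]
has degree at most $B_k$ over $\Q_\infty$.

\textit{Step 2.} Call $s$ an \textit{exponent of} $v$ if $c_{v,j,s}\ne0$ for some $j$. Fix $k_1<k_2$ in $\mc{K}$, and for an exponent $s$ put
\[\gamma_s=u^{(k_2-k_1)s}\in1+p\Z_p.\]
This is the quotient of an element of $L_{k_2}$ by an element of $L_{k_1}$. In particular $u^s$ is algebraic. Let $L_0$ be the field generated by the $\gamma_s$ for all exponents of all $v$. Then $L_0\subset\Q_p\cap L_{k_1}L_{k_2}$. Since $p$ is totally ramified in $\Q_\infty$, we have $L_0\cap\Q_\infty=\Q$, and so
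\[[L_0:\Q]=[L_0\Q_\infty:\Q_\infty]\leq B_{k_1}B_{k_2}.\]
Thus all the $\gamma_s$ lie in one number field. Choose a finite Galois extension $L/\Q$ containing $L_0$, $F$ and $\sqrt{-1}$.

\textit{Step 3.} Let $\ell$ be the prime below $v$, and suppose $c_{v,j,s}\ne0$. By Proposition \ref{propexp} (b), Lemma \ref{lemcoeffs} applies to the coefficient of $Y^j$ in $\Psi_v(u^kw,Y)$ for each $k\in\mc{K}$. It gives
\begin{equation}
\label{eqsymmetry}
\iota(c_{v,j,s}u^{ks})=c_{v,j,-s}u^{-ks}
\end{equation}
for every complex conjugation $\iota$. It also shows that the nonzero numbers $c_{v,j,\pm s}u^{\pm ks}$ are integral over $\Z[1/\ell]$. As $k$ can be arbitrarily large, both $u^s$ and $u^{-s}$ are integral over $\Z[1/\ell]$. So $\gamma_s$ is a unit away from $\ell$. Dividing the instances $k_2$ and $k_1$ of \eqref{eqsymmetry}, we also get $\iota(\gamma_s)=\gamma_s^{-1}$ for every $\iota$.

Suppose now that $\ell$ is unramified in $L$ and that its Frobenius class is the class of complex conjugation. Each prime of $L$ above $\ell$ is then fixed by some $\iota$, so $\gamma_s$ has valuation zero there. Thus $\gamma_s$ is an algebraic integer all of whose conjugates have absolute value $1$. By Kronecker's theorem it is a root of unity. Since $1+p\Z_p$ is torsion free, we get $s=0$. So $\Psi_v$ has constant coefficients, and $t_v$ is constant for every such $v$.

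\textit{Step 4.} Let $(k,\zeta)$ be arithmetic, and choose an arithmetic pair $(k',\zeta')$ with $k'\ne k$. Let $R$ and $R'$ be the sums of the representations $\theta_{\pi_x}$ over the fibers above $u^k\zeta$ and $u^{k'}\zeta'$, with multiplicities. By (H3) and Step 3, their traces agree at $\mathrm{Frob}_v$ for all $v$ as at the end of Step 3. Fix a complex conjugation $\iota\in G_F$. By the Chebotarev density theorem, the traces agree on the whole coset $\iota G_L$.

Let $H=G_L\cup\iota G_L$, and let $\mathrm{sgn}$ be the nontrivial character of $H/G_L$. Then $(1-\mathrm{sgn})(\tr R-\tr R')=0$ on $H$. So the representations
\[R\oplus(R'\otimes\mathrm{sgn})\qquad\textrm{and}\qquad R'\oplus(R\otimes\mathrm{sgn})\]
of $H$ have the same irreducible constituents. Suppose some $\pi_x$ above $u^k\zeta$ does not have CM. Then $\theta_{\pi_x}|_H$ is irreducible, so it is isomorphic to one of the three dimensional summands on the right. It is not a summand of $R'$, since these have different Hodge--Tate weights. It is not a summand of $R\otimes\mathrm{sgn}$, since these have determinant $\mathrm{sgn}$. This contradiction proves the theorem.
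\end{proof}

\begin{corollary}
\label{correlation}
If the functions $A_v$, $v\in\Sigma$, of a boundary family satisfy a nonzero polynomial relation over $\Qbar_p$, then $\pi_x$ has CM for every arithmetic $x$.
\end{corollary}

\begin{proof}
As at the start of Section \ref{seccount}, all the $\pi_x$ satisfy one nonzero polynomial $P$ with rational coefficients. Fix $k\in\mc{K}$. By Theorem \ref{thmcount}, at most $C_k$ members of $\Pi(V_k,\mf{n},\zeta)$ satisfy $P$, with $C_k$ independent of $\zeta$. The group $\Aut(\C/F'(\zeta))$ permutes these members, and the stabilizer of $\pi_x$ fixes every $A_v(x)$. So the $A_v(x)$ generate an extension of $\Q(\zeta)$ of degree at most $C_k[F':\Q]$, and Theorem \ref{thmfields} applies.
\end{proof}

\section{Variation of Hecke eigenvalues on the eigencurve}
\label{seceigencurve}

In this section $F=\Q$, $u=\exp(p)$, and $\mc{C}$ is as in the introduction. We normalize the weight map $\kappa$ so that a form of weight $k$ whose character has $p$-part $\chi$ has weight $z\mapsto z^k\chi(z)$. Then $w=\kappa(u)$ is a coordinate on each disc of weight space. We use the following results.
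\begin{enumerate}[label=(E\arabic*)]
\item The space $\mc{C}$ is a curve, its classical points are Zariski dense, and its image is the complement of a finite set in one disc of weight space. The functions $a_p$, $a_\ell$ and $d_\ell^{\pm1}$ are bounded, and $a_p$ has no zeros. See \cite{CM,Buz}.
\item For some $r_0<1$, the part of the eigencurve over $r_0<\vert w-1\vert<1$ is a disjoint union of spaces which are finite and flat over this annulus. On each of them, $\ord(a_p)$ is a constant multiple of $\ord(w-1)$. This is part of \cite[Theorem 1.2]{DY}. For the ordinary locus it already follows from Hida theory.
\item A point of $\mc{C}$ of weight $z^k\chi(z)$, with $k\geq2$, $\chi$ of finite order and $\ord(a_p)<k-1$, is classical \cite{Col}. If $\chi\ne1$, then by the theory of newforms its component at $p$ is a principal series with exactly one unramified character, and $a_p\overline{a_p}=p^{k-1}$.
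\end{enumerate}

By (E1), $\mc{C}$ meets one of the spaces in (E2). Let $X$ be the intersection. It is reduced, of pure dimension one, and finite over the annulus, so it is also flat over the annulus. Let $\Sigma$ be the set of principal primes, and put $A_\ell=a_\ell^2/d_\ell$.

Then $(X,w,(A_\ell))$ is a boundary family, with $\mf{n}=N$ and with $\mc{K}$ the set of all $k\geq2$. Indeed, for fixed $k$, the slopes above $u^k\zeta$ tend to zero as the order of $\zeta$ grows, so (E3) applies for almost all $\zeta$. We let $\pi_x$ be the automorphic representation attached to $x$, twisted by a character of $p$-power conductor so that its central character is trivial on $Z$. This is possible because $p$ is odd. If we choose $\varpi_\ell$ to correspond to $\Phi_\ell$, then $A_\ell(\pi_x)=A_\ell(x)$ by local-global compatibility \cite{Car}.

A nonzero analytic function on $\mc{C}$ has finitely many zeros in each affinoid, because $\mc{C}$ is a reduced and irreducible curve. So it has only countably many zeros in all.

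\begin{lemma}
\label{lemidentity}
Let $g$ be a bounded analytic function on $\mc{C}$, defined over a finite extension of $\Q_p$, and fix $k$. If $g$ vanishes at some point of $X$ above $u^k\zeta$ for infinitely many $\zeta$, then $g=0$.
\end{lemma}

\begin{proof}
The norm of $g|_X$ along $w$ is an element of $\mc{B}$ which vanishes at infinitely many points $u^k\zeta$. So it is zero, by \eqref{eqmulambda}. Hence $g$ has a zero in every fiber of $X$, and there are uncountably many fibers.
\end{proof}

\begin{theorem}
\label{thmeigencurve}
If $\mc{C}$ does not have CM, then $a_p$, the $a_\ell$ for $\ell$ principal, and the $d_\ell$ for $\ell\ne p$ are algebraically independent over $\Qbar_p$.
\end{theorem}

\begin{proof}
\textit{Step 1.} We first show that the $A_\ell$, $\ell\in\Sigma$, are algebraically independent. If not, Corollary \ref{correlation} shows that every arithmetic point of $X$ has CM by an imaginary quadratic field. This field is unramified outside $Np$, so there are finitely many possibilities for it. One of them therefore occurs above $u^2\zeta$ for infinitely many $\zeta$. By Lemma \ref{lemidentity}, we get $a_\ell=0$ on $\mc{C}$ for every $\ell\nmid Np$ which is inert in that field. This contradicts the hypothesis.

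\textit{Step 2.} Since $a_\ell^2=A_\ell d_\ell$, it is enough to show that the $A_\ell$, the $d_\ell$ and $a_p$ are algebraically independent. Let $\ell_1,\dotsc,\ell_m$ be distinct primes different from $p$, and put
\[y=(a_p,d_{\ell_1},\dotsc,d_{\ell_m}),\qquad \lambda=(p,\ell_1^2,\dotsc,\ell_m^2).\]
Suppose that $\sum_IP_I(A)y^I=0$, where $I$ runs over a finite set of multi-indices and the $P_I$ are polynomials in the $A_\ell$.

Let $x$ be an arithmetic point above $u^k\zeta$ with $\zeta\ne1$. Under our identification $\Qbar_p\cong\C$, the $A_\ell(x)$ are real, and $y_i(x)\overline{y_i(x)}=\lambda_i^{k-1}$ for each $i$. Taking the complex conjugate of the relation at $x$, we find that the function
\[g_k=\sum_I(\lambda^I)^{k-1}\,\overline{P}_I(A)\,y^{-I}\]
vanishes at $x$. After multiplication by a monomial in $y$, this function is bounded. So Lemma \ref{lemidentity} gives $g_k=0$ on $\mc{C}$, and this holds for every $k\geq2$.

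The integers $\lambda^I$ are distinct. By the invertibility of Vandermonde matrices, it follows that $\overline{P}_I(A)=0$ for each $I$. Step 1 now shows that every $P_I$ is the zero polynomial.
\end{proof}

\begin{corollary}
\label{corconcrete}
Assume $\mc{C}$ does not have CM.
\begin{enumerate}[label=(\alph*)]
\item If $\mc{C}$ is ordinary, then a nonzero polynomial in the functions of Theorem \ref{thmeigencurve} vanishes at only finitely many points of $\mc{C}$.
\item For all but countably many $x\in\mc{C}(\Qbar_p)$, the values of these functions at $x$ are algebraically independent over $\Q$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a), $\mc{C}$ is the generic fiber of a domain $\mathbb{I}$ which is finite over $\O[[w-1]]$, where we may take $\O$ as large as we like. The polynomial gives a nonzero element of the one dimensional noetherian domain $\mathbb{I}[1/p]$, and so it has finitely many zeros. For (b), there are countably many nonzero polynomials over $\Q$, and each has countably many zeros on $\mc{C}$.
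\end{proof}

\section{Hida families of Hilbert modular forms}
\label{sechilbert}

We return to our totally real field $F$ with its prime $\mf{p}$ of degree one, and we recall what we need from \cite[\S2]{Hid89}. The nearly ordinary cuspidal Hecke algebra of tame level $\mf{n}$ is finite and torsion free over a power series ring $\Lambda$ over $\O$. The points of $\Lambda$ are $p$-adic weights, that is, characters of the diagonal torus of $GL_2(\O_F\otimes\Z_p)$. A \textit{Hida family} is the quotient $\mathbb{I}$ of this algebra by a minimal prime. Suppose a $p$-adic weight is the product of the highest weight of some $V$ with a character of finite order. Then every point of $\mathbb{I}$ above it comes from a nearly ordinary cuspidal $\pi$ of weight $V$, and we call such points classical. At the places above $p$, this $\pi$ is a constituent of a principal series whose characters are determined on the units by the finite order character. For $v\nmid\mf{n}p$, the numbers $A_v(\pi)$ are the values of an element $A_v\in\mathbb{I}$.

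\begin{theorem}
\label{thmhilbert}
If $\mathbb{I}$ has a classical point $\pi_0$ without CM, then the $A_v$, $v\nmid\mf{n}p$, are algebraically independent over $\O[1/p]$.
\end{theorem}

\begin{proof}
We may enlarge $\O$ so that $\pi_0$ is defined over it. Let $\kappa_0$ be the $p$-adic weight of $\pi_0$, and let $k_0$ be its weight at $\tau_0$. Choose $u$ so close to $1$ that the two characters attached to $\pi_{0,\mf{p}}$ are trivial on $u$. For a character $\delta$ of $1+p\Z_p$, consider the $p$-adic weight
\[\kappa_\delta:\diag(t_1,t_2)\mapsto\kappa_0(\diag(t_1,t_2))\,\delta(\langle t_{1,\mf{p}}/t_{2,\mf{p}}\rangle),\]
where $\langle\cdot\rangle$ is the projection to $1+p\Z_p$. These weights agree with $\kappa_0$ on the center, and they are the points of a quotient $\Lambda/\mf{q}\cong\O[[1+p\Z_p]]$. As $\Lambda$ is normal, the going down theorem gives a quotient domain $\mathbb{J}$ of $\mathbb{I}$ which is finite and torsion free over $\Lambda/\mf{q}$ and which has $\pi_0$ among its points.

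Put $w=u^{k_0}\delta(u)^2$. This is a finite flat map from the generic fiber of $\mathbb{J}$ to the disc $\vert w-1\vert<1$. Suppose $w=u^k\zeta$, with $k=k_0+2m$, $m\geq0$ and $\zeta\ne1$. Then $\delta(z)=z^m\epsilon(z)$, where $\epsilon$ has finite order and $\epsilon(u)^2=\zeta$. Every point in this fiber is therefore classical. Its weight $V_k$ depends only on $k$ and has $k_{\tau_0}=k$. The two characters at $\mf{p}$ take the values $\epsilon(u)^{\pm1}$ at $u$, so the component at $\mf{p}$ is an irreducible principal series. At the other primes above $p$ the characters are unchanged on the units, so the conductor there stays bounded. Thus the part of the generic fiber of $\mathbb{J}$ over an annulus is a boundary family.

Suppose the $A_v$ satisfy a nonzero relation. By Corollary \ref{correlation}, infinitely many points of $\mathbb{J}$ have CM. Only finitely many quadratic extensions of $F$ are unramified at the finite places outside $\mf{n}p$, so one of them occurs infinitely often. For $v\nmid\mf{n}p$ inert in it, $A_v$ vanishes at infinitely many points of the one dimensional domain $\mathbb{J}[1/p]$, and so it is zero in $\mathbb{J}$. Hence $A_v(\pi_0)=0$ for all such $v$. By strong multiplicity one, $\pi_0$ has CM, which is a contradiction.
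\end{proof}

\section{Remarks on segments and epsilon factors}
\label{secremarks}

We end by restating Theorem \ref{ithmmain} in the language of \cite{Mun}. For a classical point $x$ of $\mc{C}$ and a prime $\ell\ne p$, let $\pi_{\ell,x}$ correspond under the local Langlands correspondence to the restriction of $\rho_x$ to a decomposition group at $\ell$. Its inertial type and monodromy do not depend on $x$. For families of traces this is \cite[Theorem 3.2]{Mun}, and on the eigencurve it follows from purity \cite{Sah}. So we can write
\[\pi_{\ell,x}\cong Q(\Delta_{1,\ell}\otimes\chi_{1,\ell,x},\dotsc,\Delta_{r_\ell,\ell}\otimes\chi_{r_\ell,\ell,x})\]
with fixed segments $\Delta_{i,\ell}$ and unramified characters $\chi_{i,\ell,x}$. If $\ell$ is principal then $r_\ell=2$. Otherwise $r_\ell=1$, and $a_\ell^2/d_\ell$ is constant.

Let $S$ be a finite set of primes different from $p$, and assume $\mc{C}$ does not have CM. The numbers $\chi_{i,\ell,x}(\ell)$, $\ell\in S$, define a point of a torus of dimension $\sum_{\ell\in S}r_\ell$. Theorem \ref{ithmmain} provides exactly that many regular functions on the torus which are algebraically independent on these points. The points are therefore Zariski dense, however the characters are chosen. In this sense, Mundy's rigidity theorem accounts for every algebraic constraint on the local components of $\mc{C}$ away from $p$.

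If $\pi_{\ell,x}$ is ramified and $\psi_\ell$ has conductor $\Z_\ell$, then for fixed $s$ the factor $\epsilon(\pi_{\ell,x},s,\psi_\ell)$ is a constant times a nonconstant monomial in the $\chi_{i,\ell,x}(\ell)$. So the local epsilon factors at the ramified primes away from $p$ are algebraically independent as well.

One expects the same density on eigenvarieties for groups of higher rank, away from the components obtained by functoriality from smaller groups. We do not prove this. In Section \ref{seccount}, one relation saves one factor of $p^n$, and this leaves a bounded number of forms only because the flag variety of $SL_2(\Q_p)$ has dimension one. The same point explains the hypothesis on $\mf{p}$ in Theorem \ref{ithmhilbert}.

\begin{thebibliography}{BLLS14}

\bibitem[BLLS14]{BLLS} N. Bergeron, P. Linnell, W. L\"uck and R. Sauer, \textit{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. 8 (2014); arXiv:1204.3298.

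\bibitem[Ber84]{Ber} J. Bernstein, \textit{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[Bla06]{Bla} D. Blasius, \textit{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem[Buz07]{Buz} K. Buzzard, \textit{Eigenvarieties}, in $L$-functions and Galois representations, LMS Lecture Note Ser. 320, 2007.

\bibitem[CE09]{CE} F. Calegari and M. Emerton, \textit{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[CT21]{CS} F. Calegari and N. Talebizadeh Sardari, \textit{Vanishing Fourier coefficients of Hecke eigenforms}, Math. Ann. 381 (2021); arXiv:2003.07570.

\bibitem[Car86]{Car} H. Carayol, \textit{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

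\bibitem[Cas69]{Cas} J. W. S. Cassels, \textit{On a conjecture of R. M. Robinson about sums of roots of unity}, J. Reine Angew. Math. 238 (1969).

\bibitem[Col97]{Col} R. Coleman, \textit{Classical and overconvergent modular forms of higher level}, J. Th\'eor. Nombres Bordeaux 9 (1997).

\bibitem[CM98]{CM} R. Coleman and B. Mazur, \textit{The eigencurve}, in Galois representations in arithmetic algebraic geometry, LMS Lecture Note Ser. 254, 1998.

\bibitem[DY23]{DY} H. Diao and Z. Yao, \textit{The halo conjecture for $GL_2$}, arXiv:2302.07987.

\bibitem[Har79]{Har} M. Harris, \textit{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, ibid. 121 (2000).

\bibitem[Hid89]{Hid89} H. Hida, \textit{On nearly ordinary Hecke algebras for $GL(2)$ over totally real fields}, Adv. Stud. Pure Math. 17, 1989.

\bibitem[Hid11]{Hid11} H. Hida, \textit{Hecke fields of analytic families of modular forms}, J. Amer. Math. Soc. 24 (2011), 51--80.

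\bibitem[Hid14a]{Hid14a} H. Hida, \textit{Hecke fields of Hilbert modular analytic families}, Contemp. Math. 614, 2014.

\bibitem[Hid14b]{Hid14b} H. Hida, \textit{Transcendence of Hecke operators in the big Hecke algebra}, Duke Math. J. 163 (2014), 1655--1681.

\bibitem[Laz65]{Laz} M. Lazard, \textit{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[LWX17]{LWX} R. Liu, D. Wan and L. Xiao, \textit{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).

\bibitem[Lox72]{Lox} J. H. Loxton, \textit{On the maximum modulus of cyclotomic integers}, Acta Arith. 22 (1972).

\bibitem[Mon81]{Mon} P. Monsky, \textit{On $p$-adic power series}, Math. Ann. 255 (1981).

\bibitem[Mun23]{Mun} S. Mundy, \textit{On the Bernstein--Zelevinsky classification and epsilon factors in families}, arXiv preprint, 2023.

\bibitem[Rib77]{Rib} K. Ribet, \textit{Galois representations attached to eigenforms with Nebentypus}, in Modular functions of one variable V, Lecture Notes in Math. 601, 1977.

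\bibitem[Sah17]{Sah} J. P. Saha, \textit{Purity for families of Galois representations}, Ann. Inst. Fourier 67 (2017).

\bibitem[Ser97]{Ser} J.-P. Serre, \textit{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. 10 (1997).

\bibitem[Shi78]{Shi} G. Shimura, \textit{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).

\bibitem[Shi12]{Shin} S. W. Shin, \textit{Automorphic Plancherel density theorem}, Israel J. Math. 192 (2012).

\bibitem[Ski09]{Ski} C. Skinner, \textit{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).

\bibitem[Stu21]{Stu} E. Stubley, \textit{Classical forms of weight one in ordinary families}, arXiv:2111.04834.

\bibitem[Tay89]{Tay} R. Taylor, \textit{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

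\end{thebibliography}
\end{document}
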